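\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Eh}{\mathsf{E}_{\mathbf{h}}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
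\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Bulk limits of Kronecker products for the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a random irreducible component of the tensor product
$V_\la\otimes V_\mu$ of two irreducible representations of $S(n)$, chosen
with probability proportional to its multiplicity times its dimension. The
diagram $\la$ has linear size $\sqrt n$ and a limit shape, and $\mu$ is
arbitrary.

We prove that near almost every point the boundary of the random diagram
converges to the discrete sine process, as soon as the number of boxes of
$\mu$ outside its longest row or column is much larger than $\sqrt n$ and than
the distance from $\la$ to its limit shape. The threshold $\sqrt n$ is sharp.
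\end{abstract}

\section{Introduction}

The irreducible representations $V_\la$ of the symmetric group $S(n)$ are
labelled by the set $\Y_n$ of Young diagrams with $n$ boxes. The
multiplicities in the decomposition
\[
V_\la\otimes V_\mu=\bigoplus_{\nu\in\Y_n}g_{\la\mu\nu}V_\nu
\]
are the \emph{Kronecker coefficients}. Comparing dimensions, one finds that
\[
P^{\la,\mu}(\nu)=\frac{g_{\la\mu\nu}\dim\nu}{\dim\la\,\dim\mu},
\qquad\nu\in\Y_n,
\]
is a probability measure. We call it the \emph{Kronecker measure}. This paper
is about the fine structure of the boundary of the random diagram $\nu$.

On the global scale these measures are well understood. Biane \cite{Bi1},
\cite{Bi2} proved a law of large numbers for representations whose characters
approximately factorize, tensor products among them, and he described the
limit shape by its free cumulants. \'Sniady \cite{Sn} proved the corresponding
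central limit theorem.

On the scale of single boxes, the basic result concerns the regular
representation, that is, the Plancherel measure. Its bulk limit is the discrete
sine process \cite{BOO}, \cite{J}. Bulk limits are also known for Schur--Weyl
measures and their relatives \cite{BO}, \cite{Mk}, and for random standard
tableaux of multirectangular shape \cite{BBFM}. For unitary groups, Borodin
and Kuan \cite{BK} found the bulk limits of the Plancherel characters of
$U(\infty)$. Gorin and Petrov \cite{GP} showed that multiplication by certain
characters of $U(\infty)$ produces the sine process from a rather general
initial signature. All these results start from an explicit correlation
kernel. No such kernel is known for Kronecker measures, and we are not aware of
an earlier local limit theorem for them.

We determine when a Kronecker product has the sine process in the bulk. Let the
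rows and columns of $\la$ be $O(\sqrt n)$, and let $\la$ have a limit shape.
The answer depends on the \emph{depth}
\[
d=d(\mu)=n-\max(\mu_1,\mu_1'),
\]
and there are three regimes. The precise statement is Theorem~\ref{main}.

If $d$ is of order $n$, the sine process always appears. Nothing else is
required of the two diagrams. For instance, both may be rectangles, or $\la$
may be a staircase and $\mu$ may have two equal rows.

If $\sqrt n\ll d\ll n$, then $\nu$ has the same limit shape as $\la$, up to
transposition, but the microscopic structure of $\la$ is forgotten. We again
obtain the sine process, provided that $\la$ is within $o(d)$ boxes of its
limit shape.

If $d=O(\sqrt n)$, convergence to the sine process fails, unless the limit
shape is frozen everywhere.

Convergence is proved at all but $o(\sqrt n)$ of the lattice sites along the
boundary. We do not prove it at a site prescribed in advance, and we do not
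consider the edges.

The proofs use an operator resembling one in \cite{BK}. There, in the coordinates
$\la_i-i$, multiplication by a Plancherel character acts on free fermions
through a Toeplitz matrix with symbol $\exp(\gamma^+z+\gamma^-z^{-1})$, and the
bulk kernel is an integral over an arc of a circle. We work with the operator
with symbol $z+z^{-1}$, which adds or removes one box, and we use it
variationally. At a given density, its expectation is maximal only for the
state that fills an arc. This is the ground state of \cite{LSM}; the spectral
description of the sine kernel is also the basis of \cite{BO}. It is therefore
enough to bound one expectation from below, and for that the measure does not
have to be determinantal.

For $d$ of order $n$ we get the bound from a reversible Markov chain on
diagrams, whose rates are computed from global asymptotics by a quantum
ergodicity argument in the manner of Shnirelman \cite{Shn}. In random matrix
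theory, a measure-preserving dynamics was used for a similar purpose by Che and
Landon \cite{CL}, and equidistribution of eigenvectors is combined in
\cite{PW} with the loop equations of \cite{BH}. For $d=o(n)$ we use entropy
production, an idea from hydrodynamic limits \cite{GPV}, together with a
monotonicity property of tensor multiplication.

\section{Description of the Model}

All representations are finite-dimensional and unitary. We write $\tau$ for
the normalized trace, $\|Z\|_p=\tau(|Z|^p)^{1/p}$, and $\chi^\la$ for the
normalized character of $V_\la$. If $W$ is a representation of $S(n)$ with
isotypic projections $\Pi_\nu$, the \emph{random diagram of $W$} has law
$P(\nu)=\tau(\Pi_\nu)$. For $W=V_\la\otimes V_\mu$ this is the Kronecker
measure.

The box in row $i$ and column $j$ has content $j-i$. We write $\nu\pm y$ for
$\nu$ with a box of content $y$ added or removed, and $\omega_\nu(y)$ for the
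number of boxes of content $y$ in $\nu$. The point configuration
$\mathcal L(\nu)=\{\nu_i-i\}_{i\ge1}\subset\Z$ has the indicator function
\begin{equation}\label{xi}
\xi_\nu(x)=\one_{x<0}+\omega_\nu(x)-\omega_\nu(x+1).
\end{equation}
Adding a box of content $y$ moves a particle from $y-1$ to $y$.

The \emph{transition} and \emph{cotransition} measures of $\nu\in\Y_n$ are
\[
p^\up_y(\nu)=\frac{\dim(\nu+y)}{(n+1)\dim\nu},\qquad
p^\dn_y(\nu)=\frac{\dim(\nu-y)}{\dim\nu}.
\]
By Kerov's formulas \cite{K1}, \cite{K2},
\begin{gather}
G_\nu(z):=\sum_y\frac{p^\up_y(\nu)}{z-y}
=\frac{\prod_{x\text{ removable}}(z-x)}{\prod_{y\text{ addable}}(z-y)}
=\frac1z\exp\int\frac{\xi_\nu(\lfloor u\rfloor)-\one_{u<0}}{z-u}\,du,\label{G}\\
\frac1{G_\nu(z)}=z-n\sum_x\frac{p^\dn_x(\nu)}{z-x}.\label{Ginv}
\end{gather}
In particular $p^\up(\nu)$ has mean $0$ and variance $n$. Adding a box of
content $x$ multiplies $G_\nu(z)$ by $(1-(z-x)^{-2})^{-1}$. Hence, for distinct
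diagrams $\nu$ and $\tilde\nu=\nu-x+y$ in $\Y_n$,
\begin{equation}\label{updown}
n\,p^\up_y(\nu)\,p^\dn_y(\tilde\nu)=\bigl(1-(y-x)^{-2}\bigr)^{-1}.
\end{equation}
The Jucys--Murphy element $X=\sum_{i<n}(i\,n)$ commutes with $S(n-1)$ and acts
on $V_{\nu-y}\subset V_\nu$ as the scalar $y$. Its spectral distribution on
$V_\nu$ is thus $p^\dn(\nu)$.

A \emph{continual diagram} is a compactly supported Lipschitz function
$\omega$ with $\int\omega=1$ whose \emph{density} $\rho=\one_{u<0}-\omega'$
takes values in $[0,1]$. The formulas
\[
G(z)=\frac1z\exp\int\frac{\rho(u)-\one_{u<0}}{z-u}\,du
=\int\frac{\m^\up(du)}{z-u},\qquad
\frac1{G(z)}=z-\int\frac{\m^\dn(du)}{z-u}
\]
define compactly supported probability measures $\m^\up,\m^\dn$. Every such
measure is the $\m^\dn$ of a unique $\omega$ \cite{K1}. Let $R_k(\omega)$ be
the free cumulants of $\m^\up$, so that $R_2=1$. For almost every $u$, the
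nontangential limit $G(u+i0)$ is finite and nonzero, with argument
$-\pi\rho(u)$. Therefore the densities of the absolutely continuous parts of
$\m^\up$ and $\m^\dn$ satisfy
\begin{equation}\label{energy}
\int\sqrt{\frac{d\m^\up}{du}\frac{d\m^\dn}{du}}\;du
=\int\frac{\sin\pi\rho(u)}{\pi}\,du=:\cE(\rho).
\end{equation}
The distance from $\la\in\Y_n$ to $\omega$, measured in boxes, is
\[
\dist(\la,\omega)=\sum_{y\in\Z}
\bigl|\omega_\la(y)-\sqrt n\,\omega(y/\sqrt n)\bigr|.
\]

From now on $n\to\infty$ along an arbitrary sequence, and $\la,\mu\in\Y_n$
satisfy
\begin{equation}\label{assume}
\la_1,\la_1'=O(\sqrt n),\qquad\dist(\la,\omega)=o(n),\qquad
\frac{\mu_i}n\to\alpha_i,\qquad\frac{\mu'_i}n\to\beta_i.
\end{equation}
Given the first condition, the others hold along a subsequence. Set $p_1=1$ and
$p_k=\sum\alpha_i^k+(-1)^{k-1}\sum\beta_i^k$ for $k\ge2$. Let $\sigma$ be a
fixed permutation with cycle lengths $k_1,k_2,\dots$, and let
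$|\sigma|=\sum(k_j-1)$. The theorems of Biane \cite{Bi1} and of Vershik and
Kerov \cite{VK} state, respectively, that
\begin{equation}\label{chars}
n^{|\sigma|/2}\chi^\la(\sigma)\to\prod_jR_{k_j+1}(\omega),\qquad
\chi^\mu(\sigma)\to\prod_jp_{k_j}.
\end{equation}
By \cite{Bi2}, the Kronecker measure then concentrates near the continual
diagram $\omega_*$ with
\[
R_{k+1}(\omega_*)=p_kR_{k+1}(\omega),\qquad k\ge1.
\]

The discrete sine process of density $\rho\in[0,1]$ is the determinantal
process on $\Z$ with the kernel
\[
K_\rho(x-x')=\frac{\sin\pi\rho(x-x')}{\pi(x-x')},\qquad K_\rho(0)=\rho.
\]

\begin{definition}
A sequence of random diagrams $\nu$ is \emph{locally sine} with density
$\rho(\cdot)$ if, for all $r>0$ and all distinct integers $x_1,\dots,x_k$,
\begin{equation}\label{sine}
\int_{-r}^r\Bigl|\Prob\bigl\{\lfloor u\sqrt n\rfloor+x_i\in\mathcal L(\nu)
\text{ for all }i\bigr\}-\det\bigl[K_{\rho(u)}(x_i-x_j)\bigr]\Bigr|\,du\to0.
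\end{equation}
\end{definition}

This property is preserved if we change $\nu$ by $o(\sqrt n)$ boxes, change
its law by $o(1)$ in total variation, or replace $n$ by $n-o(n)$ in
\eqref{sine}.

\begin{theorem}\label{main}
Assume \eqref{assume}, let $\nu$ be distributed according to $P^{\la,\mu}$,
and let $\rho_*$ be the density of $\omega_*$.

(1) If $\sqrt n+\dist(\la,\omega)=o(d(\mu))$, then $\nu$ is locally sine with
density $\rho_*$. In particular this holds whenever $\alpha_1,\beta_1<1$.

(2) If $d(\mu)=O(\sqrt n)$ and $0<\rho<1$ on a set of positive measure, then
$\nu$ is not locally sine with density $\rho_*$.
\end{theorem}

\textbf{Remark.} For a staircase $\la$ we have $\rho=\frac12$ on
$(-\sqrt2,\sqrt2)$ and $\dist(\la,\omega)=O(\sqrt n)$. Thus
$V_\la\otimes V_\mu$ is locally sine with density $\rho_*$ if and only if
$d(\mu)/\sqrt n\to\infty$. The same criterion holds for any $\la$ obtained by
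rounding a fixed shape that is not frozen everywhere.

\textbf{Remark.} If $\alpha_1=\beta_1=0$, then
$\rho_*(u)=\pi^{-1}\arccos(u/2)$ on $[-2,2]$, as for the Plancherel measure.
Otherwise $\rho_*$ generally depends on both factors.

\section{Random diagrams as fermionic point processes}

This section applies to arbitrary representations. Given a random diagram and
integers $y$ and $M\ge1$, let $\mathsf p$ be the law of its configuration in
the window $\{y-M,\dots,y+M-1\}$. Set
\[
e_y^M=\sum_\eta\sqrt{\mathsf p(\eta)\,\mathsf p(\eta^y)}\le1.
\]
Here $\eta$ runs over the configurations that contain $y-1$ but not $y$, and
$\eta^y$ is obtained by moving that particle to $y$. By the Cauchy--Schwarz
inequality, shrinking the window can only increase this sum.

\begin{proposition}\label{variational}
Let $\rho$ be the density of a continual diagram. Suppose that

(a) $\E\,\xi_\nu(\lfloor u\sqrt n\rfloor)\to\rho(u)$ in the weak$^*$ topology
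of $L^\infty(\R)$;

(b) for every $\eps>0$ there is $r$ such that, for every $M$,
\[
\liminf_{n\to\infty}\frac1{\sqrt n}\sum_{|y|\le r\sqrt n}e_y^M\ge\cE(\rho)-\eps.
\]
Then $\nu$ is locally sine with density $\rho$.
\end{proposition}

\begin{proof}
Cut $\Z$ into blocks of $M\ge2$ sites. For a block $I$, let $\mathsf p$ be the
law of the configuration in $I$, and let $\theta/\pi$ be the mean of $\rho$ over
the corresponding interval of length $M/\sqrt n$. In the fermionic Fock space
over $\ell^2(\Z)$ take the unit vector
\[
\Psi=\sum_{\eta=\{\eta_1<\eta_2<\cdots\}\subset I}\sqrt{\mathsf p(\eta)}\;
\delta_{\eta_1}\wedge\delta_{\eta_2}\wedge\cdots.
\]
Let $\psi(f)$ denote annihilation operators, $\psi_x=\psi(\delta_x)$, and
$\gamma(x,x')=\langle\psi_x\Psi,\psi_{x'}\Psi\rangle$. Then
$0\le\gamma\le\one_I$ and $\gamma(x,x)=\E\,\xi_\nu(x)$ on $I$. A jump between
neighboring sites produces no sign, so $\gamma(y-1,y)\ge e_y^M$ when
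$y-1,y\in I$.

Let $J=J_+-J_-$ be the Toeplitz operator with symbol $\cos\phi-\cos\theta$,
split into its positive and negative parts. Define
\begin{align*}
\Delta_I&=\Tr J_+(\one_I-\gamma)+\Tr J_-\gamma\\
&=M\,\frac{\sin\theta-\theta\cos\theta}{\pi}-\sum_y\gamma(y-1,y)
+\cos\theta\sum_x\gamma(x,x).
\end{align*}
The first line shows that $\Delta_I\ge0$. Sum the second line over the blocks
that meet $[-r\sqrt n,r\sqrt n]$. The step function $\theta$ tends to $\pi\rho$
in $L^1$, so by (a) the terms with $\cos\theta$ cancel in the limit. The
jumps between different blocks account for at most $2r\sqrt n/M+O(1)$ in (b).
Thus
\begin{equation}\label{deficit}
\limsup\frac1{\sqrt n}\sum_I\Delta_I\le\eps+\frac{2r}M.
\end{equation}

The operator $K=K_{\theta/\pi}$ is the projection onto $\{|\phi|<\theta\}$. If
$Q$ is the spectral projection $\{|J|<\delta\}$, then $Q(x,x)\le C\sqrt\delta$,
$K\le J_+/\delta+Q$ and $1-K\le J_-/\delta+Q$. Put
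$a_x=\psi((1-K)\delta_x)$ and $b_x=\psi(K\delta_x)^*$. Then
\begin{align*}
\sum_{x\in I}\bigl(\|a_x\Psi\|^2+\|b_x\Psi\|^2\bigr)
&\le\Tr(1-K)\gamma+\Tr K(\one_I-\gamma)+\sum_{x\in I,\,x'\notin I}K(x-x')^2\\
&\le\Delta_I/\delta+CM\sqrt\delta+C\log M.
\end{align*}

The probability that distinct sites $z_1,\dots,z_k\in I$ are occupied equals
$\langle\Psi,\prod\psi_{z_i}^*\psi_{z_i}\Psi\rangle$. Substitute
$\psi_x=a_x+b_x^*$ and move all the $a_x,b_x$ to the right by the
anticommutation relations. By Wick's formula the constant term is
$\det[K(z_i-z_j)]$. Every other term ends with some $a_{z_i}$ or $b_{z_i}$, or
begins with the adjoint of one. So the probability differs from the
determinant by at most $C_k\sum_i(\|a_{z_i}\Psi\|+\|b_{z_i}\Psi\|)$.

Consider the integral in \eqref{sine} over a fixed interval $[-r_0,r_0]$. We may
assume $r\ge r_0$. By \eqref{deficit} and the Cauchy--Schwarz inequality, its
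upper limit is at most
\[
C\Bigl(\frac{\eps+r/M}\delta+\sqrt\delta+\frac{\log M}M\Bigr)^{1/2}+\frac CM,
\]
where $C$ depends only on $r_0,x_1,\dots,x_k$. The last term accounts for the
translates of $\{x_i\}$ that do not fit in one block. Let $M\to\infty$, then
$\eps\to0$, then $\delta\to0$.
\end{proof}

We now give a way to check (b) from global information. Let $W$ be a
representation of $S(n)$ and $H=X/\sqrt n$. For an operator $U$ on $W$ that
commutes with $S(n-1)$, write
\[
U_i=(i\,n)U(i\,n),\qquad U_n=U,\qquad
\langle U\rangle=\frac1n\sum_{i=1}^nU_i.
\]
The operator $\langle U\rangle$ commutes with $S(n)$. In particular
$\langle H^l\rangle$ acts on $\Pi_\nu W$ as $\sum_yp_y^\dn(\nu)(y/\sqrt n)^l$,
and we regard it as a random variable.

\begin{theorem}\label{criterion}
Let $A$ be a self-adjoint operator on $W$ that commutes with $S(n-1)$, with
$\|A\|\le1$. Put $A'=n^{-1/2}\sum_{i<n}A_i(i\,n)A_i$. Assume the following as
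$n\to\infty$.

(i) For a continual diagram with density $\rho$, we have
$\langle H^l\rangle\to\int u^l\,\m^\dn(du)$ in $L^p$ for all $l$ and all
$p<\infty$.

(ii) The joint moments of $(A,H)$ converge to those of self-adjoint elements
$(\ba,\bh)$ of a tracial von Neumann algebra. Moreover $\langle A^2\rangle$ is a
scalar and $\|A'-AHA\|_2\to0$.

(iii) Let $\Eh$ be the conditional expectation onto the functions of $\bh$. For
$\by=\ba$, $\ba^2$ and $\ba\bh\ba$, the orthogonal projection of $\by$ onto
the commutant of $\bh$ equals $\Eh\by$. The function
$v=\Eh(\ba^2)-(\Eh\ba)^2$ is positive $\m^\dn$-almost everywhere.

Then the random diagram of $W$ is locally sine with density $\rho$.
\end{theorem}

The operator $A$ defines a Markov chain that moves one box of $\nu$. The rate of
removing a given box will be read from $W$, and the rate of adding one from
$\Ind W=\mathbb C[S(n+1)]\otimes_{S(n)}W$. The next lemma, a form of Mackey's
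formula, connects the two. For $U_0$ commuting with $S(n)$ and $U$ commuting
with $S(n-1)$, define an operator on $\Ind W$ by
\[
\cR(U_0,U)(\sigma\otimes w)=\sigma\otimes U_0w
+\frac1{\sqrt n}\sum_{i=1}^n\sigma\,(i\;n{+}1)\otimes U_iw.
\]
It is well defined because $\sigma U_i\sigma^{-1}=U_{\sigma(i)}$ for
$\sigma\in S(n)$, and it commutes with $S(n+1)$. We abbreviate $\cR(U_0,0)$ to
$U_0$.

\begin{lemma}\label{rotation}
We have $\cR(U_0,U)^*=\cR(U_0^*,U^*)$ and
\begin{gather*}
\|\cR(U_0,U)\|_2^2=\|U_0\|_2^2+\|U\|_2^2,\qquad
U_0\,\cR(0,U)\,V_0=\cR(0,U_0UV_0),\\
\cR(0,U)\,\cR(0,V)=\cR\Bigl(\langle UV\rangle,\
n^{-1/2}\sum_{i<n}(i\,n)UV_i\Bigr).
\end{gather*}
\end{lemma}

\begin{proof}
By equivariance it is enough to test these identities on the vectors
$e\otimes w$. The first three hold because $e\otimes W$ and the spaces
$(i\;n{+}1)\otimes W$ are mutually orthogonal. The product in the last one sends
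$e\otimes w$ to $n^{-1}\sum_{i,j}(i\;n{+}1)(j\;n{+}1)\otimes U_jV_iw$. The terms
with $i=j$ give $\langle UV\rangle$. In the others use
$(i\;n{+}1)(j\;n{+}1)=(j\;n{+}1)(i\,j)$.
\end{proof}

For $\nu\ne\tilde\nu$ set $\Phi(\nu,\tilde\nu)=\|\Pi_{\tilde\nu}A\Pi_\nu\|_2^2$.
This function is symmetric. Since $A$ commutes with $S(n-1)$, it vanishes unless
$\tilde\nu=\nu-x+y$ for some $x\neq y$. Define the rates $q^\up,q^\dn$ by
\[
P(\nu)q_y^\up(\nu)=\sum_{x\ne y}\Phi(\nu,\nu-x+y),\qquad
P(\nu)q_x^\dn(\nu)=\sum_{y\ne x}\Phi(\nu,\nu-x+y).
\]

\begin{lemma}\label{rates}
Assume (i)--(iii).

(1) For fixed $M$, the total $\Phi$-weight of the moves with $|x-y|\le M$ tends
to zero.

(2) For every $\eps>0$ there are real polynomials $f^\up,f^\dn$ such that
$\|f^\dn-v\|_{L^1(\m^\dn)}<\eps$ and
\[
\limsup\sum_y\E\bigl|q_y^\bullet(\nu)-f^\bullet(y/\sqrt n)\,p_y^\bullet(\nu)\bigr|
<\eps\qquad\text{for }\bullet\in\{\up,\dn\}.
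\]
\end{lemma}

\begin{proof}
Let $Q_y$ be the spectral projection of $X$ at $y$, and let
$\cD(Z)=\sum_\nu\Pi_\nu Z\Pi_\nu$. On the $\kappa$-isotypic subspace for
$S(n-1)$ we have $Q_y=\Pi_{\kappa+y}$. So $\cD(Z)=\sum_yQ_yZQ_y$ when $Z$
commutes with $S(n-1)$.

Let $Y$ be one of $A,A^2,AHA$, with limit $\by$. For a real polynomial $f$ put
$Z=Y-f(H)$. The positive measure
$\sum_{x,y}\|Q_yZQ_x\|_2^2\,\delta_{(x,y)/\sqrt n}$ has moments
$\tau(H^kZH^lZ)$. It therefore converges weakly to the analogous compactly
supported measure built from $\by-f(\bh)$ and $\bh$. By (iii), the limit gives
the diagonal the mass $\|\Eh\by-f(\bh)\|_2^2$. Hence, for fixed $M\ge0$,
\begin{equation}\label{QE}
\limsup\sum_{|x-y|\le M}\|Q_yZQ_x\|_2^2\le\|\Eh\by-f(\bh)\|_2^2.
\end{equation}
The right side can be made arbitrarily small. Taking $Y=A$ and keeping the terms
with $x\ne y$ proves (1).

Call a sequence of operators \emph{close to polynomials in $H$} if the upper
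limit of its $\|\cdot\|_2$-distance to $f(H)$ can be made arbitrarily small by
choosing $f$. By \eqref{QE} with $M=0$, and by (ii), this holds for $\cD(A)$,
$\cD(A^2)$ and $\cD(A')$. Now
\[
P(\nu)p^\dn_x(\nu)=\tau(\Pi_\nu Q_x),\qquad
P(\nu)q_x^\dn(\nu)=\tau\bigl(\Pi_\nu Q_x(\cD(A^2)-\cD(A)^2)\bigr).
\]
So for $\bullet={\dn}$ the sum in (2) is at most
$\|\cD(A^2)-\cD(A)^2-f^\dn(H)\|_1$. Take $f^\dn=f_2-f_1^2$, where $f_j$
approximates $\Eh(\ba^j)$ in $L^2(\m^\dn)$. This proves the claims about
$f^\dn$.

On $\Ind W$ put $\hat A=\cR(0,A)$ and $\hat H=\cR(0,1)$. The operator
$\sqrt n\hat H$ is right multiplication by the Jucys--Murphy element of
$S(n+1)$, so it acts on $V_{\nu+y}\subset\Ind V_\nu$ as $y$. Let $\hat Q_y$ be
its spectral projections. Lemma~\ref{rotation} gives
$\Phi(\nu,\tilde\nu)=\|\Pi_{\tilde\nu}\hat A\Pi_\nu\|_2^2$. As $\hat A$ commutes
with $S(n+1)$,
\[
P(\nu)p^\up_y(\nu)=\tau(\Pi_\nu\hat Q_y),\qquad
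P(\nu)q_y^\up(\nu)=\tau\bigl(\Pi_\nu\hat Q_y(\cD(\hat A^2)-\cD(\hat A)^2)\bigr).
\]
The same lemma gives
\begin{gather*}
\cD(\hat A)=\cR(0,\cD(A)),\qquad\cD(\hat A^2)=\cR(\tau(A^2),\cD(A')),\\
\cR(0,H^{l+1})=\hat H\,\cR(0,H^l)-\langle H^l\rangle.
\end{gather*}
By (i) and \eqref{Ginv}, each moment of $\hat H$ stays bounded. The last
identity and (i) then show that $\cR(0,H^l)$ differs by $o(1)$ in $\|\cdot\|_2$
from a fixed real polynomial in $\hat H$. Since $\cR$ is an isometry,
$\cD(\hat A)$ and $\cD(\hat A^2)$ are close to polynomials in $\hat H$. We
obtain $f^\up$ in the same way as $f^\dn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By (i) and \eqref{Ginv}, $\sqrt n\,G_\nu(z\sqrt n)\to G(z)$ in probability for
$\im z>0$. Hence the rescaled measures $\E p^\up,\E p^\dn$ converge to
$\m^\up,\m^\dn$. By \eqref{G}, $-\pi^{-1}\arg G_\nu$ is the Poisson integral of
$\xi_\nu(\lfloor\cdot\rfloor)$, so condition (a) of
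Proposition~\ref{variational} holds.

Since $\Phi$ is symmetric, $\E q_y^\up=\E q_y^\dn=:\Phi_y$. By
Lemma~\ref{rates}, the measures $\sum_y\Phi_y\delta_{y/\sqrt n}$ converge to
$\Phi_\infty=v\,\m^\dn$, and $\Phi_\infty-f^\up\m^\up$ has total variation at
most $\eps$. Therefore
\[
\Phi_\infty=v\,\m^\dn=\hat v\,\m^\up
\]
for some $\hat v\ge0$, and $f^\up\to\hat v$ in $L^1(\m^\up)$ as $\eps\to0$.

Fix $M\ge2$ and $\delta>0$, and put $F^\bullet=\max(f^\bullet,0)+\delta$. Fix $y$,
and evaluate these functions at $y/\sqrt n$. For the moves
$\tilde\nu=\nu-x+y$ define
\[
\Phi'(\nu,\tilde\nu)=\Phi(\nu,\tilde\nu)\,\one_{|x-y|>M}
\min\Bigl(1,\frac{F^\up p_y^\up(\nu)}{q_y^\up(\nu)},
\frac{F^\dn p_y^\dn(\tilde\nu)}{q_y^\dn(\tilde\nu)}\Bigr).
\]
By Lemma~\ref{rates}, passing from $\Phi$ to $\Phi'$ loses a weight of at most
$2\eps+o(1)$, summed over all $y$.

Consider the moves for which $\nu$ has the configuration $\eta$ in the window
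around $y$. If $\Phi'>0$, then $\tilde\nu$ has the configuration $\eta^y$ there.
Summing over these moves,
\[
\sum\frac{\Phi'(\nu,\tilde\nu)}{p_y^\up(\nu)}\le F^\up\mathsf p(\eta),\qquad
\sum\frac{\Phi'(\nu,\tilde\nu)}{p_y^\dn(\tilde\nu)}\le F^\dn\mathsf p(\eta^y).
\]
By \eqref{updown} and the Cauchy--Schwarz inequality,
\[
\sqrt{n(1-M^{-2})}\,\sum\Phi'(\nu,\tilde\nu)\le
\sqrt{F^\up F^\dn\,\mathsf p(\eta)\,\mathsf p(\eta^y)}.
\]
Divide by $\sqrt{nF^\up F^\dn}$ and sum over $\eta$ and $y$. If $(-r,r)$
contains the support of $\m^\dn$, we get
\[
\liminf\frac1{\sqrt n}\sum_{|y|\le r\sqrt n}e_y^M\ge\sqrt{1-M^{-2}}
\Bigl(\int\frac{d\Phi_\infty}{\sqrt{F^\up F^\dn}}-\frac{2\eps}\delta\Bigr).
\]
Let $\eps\to0$ and then $\delta\to0$. The expression in parentheses tends to
$\int(v\hat v)^{-1/2}d\Phi_\infty$. Since $v>0$, this is at least $\cE(\rho)$ by
\eqref{energy}. The factor $\sqrt{1-M^{-2}}$ may be dropped because $e_y^M$
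is nonincreasing in $M$. This proves (b).
\end{proof}

\section{Limits}

\subsection{Limit Shape and Joint Moments}

In this subsection and the next, $\max(\alpha_1,\beta_1)<1-c$ with $c>0$. Let
$W=V_\la\otimes V_\mu$. Write $s_i$ and $t_i$ for the action of $(i\,n)$ on the
first and on the second factor, and $X^\mu=\sum_{i<n}t_i$. Take any functions
$F=F_n:\R\to[-1,1]$ whose Lipschitz constants tend to zero, and set
\[
H=\frac1{\sqrt n}\sum_{i<n}s_it_i,\qquad
B=\frac1{\sqrt n}\sum_{i<n}s_i,\qquad
T=\frac{X^\mu}{n-1},\qquad A=F(X^\mu).
\]
For large $n$ we have $\|T\|\le1-c$. Pass to a subsequence along which the joint
spectral distribution of the commuting operators $A,T$ converges to a measure
$\varpi(da,dt)$.

\begin{proposition}\label{moments}
Conditions (i) and (ii) of Theorem~\ref{criterion} hold, with the diagram
$\omega_*$. Moreover, one can take $\bh=\bh_0+\sqrt c\,\bs$, where $\bs$ is a
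standard semicircular element that is free from a von Neumann algebra $\cN$
containing $\ba$ and $\bh_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the first factor.} Let $\sigma=(i_1\,n)\cdots(i_l\,n)$ involve $b$
distinct indices, and multiply the factors from left to right. The first
occurrence of an index increases $|\sigma|$. So $|\sigma|\ge2b-l$, with equality
exactly when every later occurrence splits the cycle of $n$. That cycle behaves
as a stack. The first occurrence of $i$ puts $i$ on top, and a second one splits
off $i$ and everything above it as a separate cycle. Thus equality holds exactly
when each index occurs at most twice and the resulting pairs do not cross,
cf.~\cite{IR}. In that case draw the pairs as arcs in a half-plane. The cycles
of $\sigma$ correspond to the regions cut out by the arcs, and a region with $k$
unpaired positions gives a cycle of length $k+1$.

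There are $n^b(1+o(1))$ index sequences with a given pattern of coincidences. By
\eqref{chars}, $n^{b-l/2}\chi^\la(\sigma)$ tends to
$\prod_{\text{regions}}R_{k+2}(\omega)$ for a noncrossing partial pairing, and
to zero for any other pattern. The sum of these products is the $l$th moment of
the limit distribution $\mathfrak b$ of $B$, which has compact support.

\emph{Step 2: joint moments.} Write $H=BT+S$, where
$S=n^{-1/2}\sum_is_i(t_i-T)$. Expand the trace of a word in $A,T,B,S$ over the
indices of the letters $B$ and $S$. Each term is a trace on $V_\la$ times a
bounded trace on $V_\mu$, and both depend only on the pattern. By Step 1, only
noncrossing partial pairings contribute.

In the trace on $V_\mu$ we may average any index over all $i<n$, with an error
$O(1/n)$. If the index of a letter $S$ does not recur at another letter $S$, the
average vanishes. So the letters $S$ are paired among themselves. For a function
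$g$ of $X^\mu$, Schur's lemma gives $\langle g\rangle=\tau(g)$, and hence
\[
\frac1{n-1}\sum_{i<n}(t_i-T)g(t_i-T)=\tau(g)-T^2g+O(\|g\|/n).
\]
This evaluates the trace on $V_\mu$, starting from the innermost pair. For a
fixed pairing of the letters $S$, the sum over the patterns of the letters $B$
factorizes over its regions. A region with $k$ letters $B$ contributes the $k$th
moment of $\mathfrak b$.

Let $\mathcal B=L^\infty(\mathfrak b\otimes\varpi)$, with coordinates
$\mathbf b,\ba,\mathbf t$. We have found that the limit of the trace is a sum
over noncrossing pairings of the letters $S$, in which a pair enclosing
$f\in\mathcal B$ is replaced by
\[
\Gamma(f)=\tau(f)-\mathbf t^2\int f\,d\mathfrak b.
\]
This is the moment formula of a $\mathcal B$-valued semicircular element with
covariance $\Gamma$. Such an element exists in a tracial von Neumann algebra for
every normal completely positive covariance that is symmetric with respect to
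$\tau$, and adding a free semicircular element of variance $c$ adds $c\tau$ to
the covariance \cite{Sh}. So it is enough to show that $\Gamma-c\tau$ is
positive, complete positivity being automatic on a commutative algebra. We can
then take $\mathbf S_0$ with this covariance, set
$\bh_0=\mathbf b\mathbf t+\mathbf S_0$, and let $\cN$ be generated by
$\mathcal B$ and $\mathbf S_0$.

\emph{Step 3: positivity.} The operator $t_iX^\mu t_i-t_i$ comes from the group
algebra of $S(n-1)$, so it commutes with $X^\mu$. Let $\phi$ be uniformly
bounded, with Lipschitz constant $o(1)$, and put $g=\phi(X^\mu)$. A Lipschitz
function of a Hermitian matrix is Lipschitz in $\|\cdot\|_2$ with the same
constant. Hence
\begin{equation}\label{almost}
\|g_i-\tilde g\|_2=o(1),\qquad\text{where }
\tilde g=\phi(t_iX^\mu t_i-t_i)\text{ commutes with }g.
\end{equation}
Apply this to $g=f(A,T)$, with $f\ge0$ bounded and Lipschitz. We get
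\[
|\tau(g^2T)|=|\tau(gg_it_i)|\le\tau(g\tilde g)+o(1)
=\tau(gg_i)+o(1)=\tau(g)^2+o(1).
\]
Passing to the limit and approximating indicators gives
$|\int_Et\,d\varpi|\le\varpi(E)^2$ for every Borel set $E$. (Okounkov \cite{Ok}
uses an inequality of this kind in his proof of Thoma's theorem.) So a set of
positive measure on which $t\ge u>0$, or on which $t\le-u$, has measure at least
$u$. Applying this to the level sets of a function $f\ge0$ gives
$|t|f\le\int f\,d\varpi$ almost everywhere. Since $|t|\le1-c$, the map
$\Gamma-c\tau$ is positive.

\emph{Step 4: the remaining conditions.} By Schur's lemma $\langle A^2\rangle$
is a scalar. Also $A'-AHA=n^{-1/2}\sum_is_i[A_i,A]t_i$. For $i\ne j$ we have
$\tau(s_is_j)=O(1/n)$ by \eqref{chars}. So
$\|A'-AHA\|_2\le C\|[A_1,A]\|_2$, which tends to zero by \eqref{almost}. This
proves (ii).

For (i), expand $\E\prod_{j=1}^k\langle H^{l_j}\rangle$ as a sum over $k$ stars
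of transpositions, with $l=\sum l_j$ edges in all and the prefactor
$n^{-k-l/2}$. Suppose the union of the stars has $b$ vertices and $k'\le k$
components. At least $b-k'$ of the factors join two cycles, so their product
satisfies $|\sigma|\ge2(b-k')-l$. By \eqref{chars} such a pattern contributes
$O(n^{k'-k})$. Only disjoint stars survive, and for them the limits in
\eqref{chars} factorize. Thus the expectation tends to $\prod\tau(\bh^{l_j})$.
This is (i) for the continual diagram whose $\m^\dn$ is the distribution of
$\bh$. It is the limit shape of $\nu$, so it equals $\omega_*$.
\end{proof}

\subsection{Bulk Limits with $d(\mu)\propto n$}

We next check condition (iii). The computation uses the subordination function
for a semicircular summand, see \cite{Bi3}.

\begin{lemma}\label{masa}
Let $\bh=\bh_0+\sqrt c\,\bs$, with $\bh_0\in\cN$ self-adjoint and $\bs$ a
standard semicircular element free from $\cN$.

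(1) If $\by$ is a self-adjoint polynomial in $\bs$ and elements of $\cN$, its
projection onto the commutant of $\bh$ is $\Eh\by$.

(2) There is $c'>0$ such that $\Eh\by\ge c'\tau(\by)$ for all positive
$\by\in\cN$.
\end{lemma}

\begin{proof}
For $z=x+i\eps$ put $G=(z-\bh)^{-1}$, $m=\tau(G)$, $w=z-cm$ and
$g=(w-\bh_0)^{-1}$. Take a self-adjoint $\by\in\cN$. We use semicircular
integration by parts, $\tau(\bs Z)=(\tau\otimes\tau)(\partial Z)$, where the
derivation $\partial$ vanishes on $\cN$ and $\partial G=\sqrt c\,G\otimes G$.
With $Z=G\by g$ and $Z=G\by G^*\by g$ it gives
\[
\tau(\by G)=\tau(\by g),\qquad
\tau(G\by G^*\by)=\tau(\by g^*\by g)+c\,\tau(G\by G^*)\,\tau(\by gg^*).
\]
By the first identity,
$-\im\tau(\by G)=\eps\,\tau(G\by G^*)=\im w\;\tau(\by gg^*)$. As
$\im w=\eps+c|\im m|$, the case $\by=1$ shows that
$\tau(gg^*)\le\min(1/c,\tau(GG^*))$. The second identity and the
Cauchy--Schwarz inequality now give
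\begin{align*}
\eps\,\tau(G\by G^*\by)
&\le\eps\|\by\|^2\tau(gg^*)+\frac{(\im\tau(\by G))^2}{|\im m|}\\
&\le\eps\|\by\|^2\tau(gg^*)+\tau\bigl((\Eh\by)^2\,|\im G|\bigr).
\end{align*}
Integrate against $dx/\pi$. The right side becomes $O(\eps)+\|\Eh\by\|_2^2$. On
the left use
\[
\frac\eps\pi\int\frac{dx}{(z-u)(\bar z-u')}=\frac{2i\eps}{u'-u+2i\eps}
\to\one_{u=u'}\qquad(\eps\to0).
\]
So the left side tends to the squared norm of the projection of $\by$ onto the
commutant. This proves (1) for $\by\in\cN$. In general, realize $\bs$ as
$\sqrt{1-\delta}\,\bs_1+\sqrt\delta\,\bs_2$ with free semicircular elements, and
adjoin $\bs_1$ to $\cN$. The case just proved applies to the enlarged algebra,
and $\by$ lies within $O(\sqrt\delta)$ of it. Let $\delta\to0$.

For (2), note that $|m|^2\le\tau(gg^*)\le1/c$. So for bounded $z$ the number $w$
is bounded and $gg^*\ge c_1>0$. For positive $\by\in\cN$ this gives
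$-\im\tau(\by G)\ge cc_1\tau(\by)|\im m|$, and Stieltjes inversion finishes the
proof.
\end{proof}

Apply (2) to $(\ba-u)^2$ for all rational $u$. It follows that
$v\ge c'(\tau(\ba^2)-\tau(\ba)^2)$. Thus (iii) holds as soon as $\ba$ is not a
scalar. This cannot always be arranged for $\mu$ itself, since a rectangle has
only one removable box, but it can for a nearby diagram.

\begin{lemma}\label{spread}
There are diagrams $\zeta\subset\mu$ with $|\mu\setminus\zeta|=o(\sqrt n)$, and
functions $F:\R\to[-1,1]$ with Lipschitz constants $o(1)$, such that the
variance of $F$ under $p^\dn(\zeta)$ stays bounded away from zero.
\end{lemma}

\begin{proof}
By \eqref{chars}, $\tau(T^k)\to p_{k+1}$. If the limit distribution of $T$ is
not a point mass, take $\zeta=\mu$ and $F(x)=x/n$ on $[-n,n]$. Otherwise
$\chi^\mu(\sigma)\to t^{|\sigma|}$ for a number $|t|\le1-c$.

In that case fix $j$ and consider $Y=\sum_{i>n-j}((1\,i)-(2\,i))$ on $V_\mu$. In
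the expansion of $\tau(Y^k)$, a term in which some index $i$ occurs only once
tends to zero. Hence
\[
\|Y\|_2^2\to2j(1-t^2)\ge2cj,\qquad\limsup\|Y\|_4^4\le48j^2.
\]
Choose $\delta>0$ with $4\delta+(192\delta)^{1/4}<\sqrt{2c}$, and put
$L=\delta\sqrt j$. Call a diagram \emph{spread} if its cotransition measure has
mass at least $\delta$ at distance at least $L$ from its median.

Suppose that neither $\mu$ nor any of its subdiagrams of size $n-j$ is spread.
For $a\in\{1,2\}$ and $k\in\{n,n-j\}$, let $Z_a^k$ be
$\sum_{i\le k,\,i\ne a}(a\,i)$ minus the central element of $\mathbb C[S(k)]$
that acts on each $V_\kappa$ as the median of $p^\dn(\kappa)$. Then
$Y=Z_1^n-Z_2^n-Z_1^{n-j}+Z_2^{n-j}$. Each spectral projection $\{|Z_a^k|<L\}$
has trace at least $1-\delta$. The projection $Q$ onto the intersection of
their ranges satisfies $\tau(1-Q)\le4\delta$ and $\|YQ\|\le4L$. So
$\|Y\|_2\le4L+(4\delta)^{1/4}\|Y\|_4$, which is false for large $n$.

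Thus some $\zeta$ is spread. Let $F(x)$ be $(x-\text{median})/L$, truncated to
$[-1,1]$. Its variance is at least $\delta/4$. Finally let $j\to\infty$ slowly
with $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1) for $\alpha_1,\beta_1<1$]
Take $\zeta$ and $F$ from Lemma~\ref{spread}, and let $k=|\zeta|$. For any choice
of $\kappa\subset\la$ with $|\kappa|=k$, the pair $(\kappa,\zeta)$ satisfies
\eqref{assume} with the same limits. By Proposition~\ref{moments},
Lemma~\ref{masa} and Theorem~\ref{criterion}, every subsequence has a further
one along which the random diagram of $V_\kappa\otimes V_\zeta$ is locally sine
with density $\rho_*$. So this holds along the whole sequence, uniformly in
$\kappa$. It therefore holds for $(\Res V_\la)\otimes V_\zeta$.

Let $Q$ be the $\zeta$-isotypic projection in $V_\mu$. Let $\Pi_\nu$ and
$\Pi_{\bar\nu}$ be the isotypic projections for the diagonal actions of $S(n)$
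and $S(k)$ on $W$. The numbers
$\tau((1\otimes Q)\Pi_\nu\Pi_{\bar\nu})/\tau(Q)$ form a probability measure on
the pairs $\bar\nu\subset\nu$. Under it, $\bar\nu$ is the random diagram of
$(\Res V_\la)\otimes V_\zeta$. To find the law of $\nu$, average $1\otimes Q$
over conjugation by $S(n)$, which gives the scalar $\tau(Q)$. So $\nu$ has law
$P^{\la,\mu}$. The two diagrams differ by $o(\sqrt n)$ boxes, and the claim
follows.
\end{proof}

\subsection{Bulk Limits with $\sqrt n\ll d(\mu)\ll n$}

Assume now that $d=o(n)$ and $\sqrt n+\dist(\la,\omega)=o(d)$. Transposing $\mu$
transposes $\nu$. This reflects the configuration and exchanges particles with
holes, so it takes sine processes to sine processes. We may therefore assume
that $\mu_1=n-d$, and then $\rho_*=\rho$.

For a positive definite function $\phi$ on $S(n)$ with $\phi(e)=1$, the element
$g_\phi=\sum\phi(\sigma^{-1})\sigma$ of the group algebra is positive. Let
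$\phi^\circ(\sigma)=\phi(\sigma)\one_{\sigma(1)=1}$, let $\tr$ denote the
coefficient of $e$, and define
\[
\cA(\phi)=\tr\bigl(g_\phi^{1/2}g_{\phi^\circ}^{1/2}\bigr)\ge0.
\]
The function $\tr(g^{1/2}\tilde g^{1/2})$ is jointly concave \cite{L}, and it does
not decrease when a trace-preserving completely positive map is applied to both
arguments \cite{U}. Pointwise multiplication by a normalized positive definite
function $\phi'$ is such a map. Hence
\begin{equation}\label{mono}
\cA\text{ is concave, and }\cA(\phi\phi')\ge\cA(\phi).
\end{equation}

Suppose $\phi$ is a character of $S(m)$, extended by zero. Let $P_m$ and
$P_{m-1}$ be the laws of its random diagram and of that of its restriction. Then
$g_\phi$ acts on $V_\nu$ as $m!\,P_m(\nu)/\dim^2\nu$, and similarly for
$g_{\phi^\circ}$. Therefore
\begin{equation}\label{affinity}
\cA(\phi)=\frac1{\sqrt m}\sum_{\kappa,y}\sqrt{P_{m-1}(\kappa)P_m(\kappa+y)}
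=\E\sum_y\sqrt{p_y^\up(\kappa)\,P(y\mid\kappa)},
\end{equation}
where $\kappa$ has law $P_{m-1}$ and
$P(y\mid\kappa)=P_m(\kappa+y)p_y^\dn(\kappa+y)/P_{m-1}(\kappa)$. For a character
of $S(m)\times S(k)$, with the point $1$ in the first factor, the same
computation gives the last expression with $P(y\mid\kappa,\zeta)$ in place of
$P(y\mid\kappa)$. Here $\zeta$ is the diagram of the second factor. Put
\[
\cA_{m,k}=\cA\bigl(\chi^\la\one_{S(m)\times S(k)}\bigr).
\]
By \eqref{mono}, this is nonincreasing in $m$ and $k$.

\begin{proposition}\label{relax}
We have $\liminf\cA_{n-d,0}\ge\cE(\rho)$.
\end{proposition}

\begin{proof}
Let $\la^{(n)}=\la,\la^{(n-1)},\dots$ be the chain of cotransition steps, so that
$\la^{(m)}$ is the random diagram of $V_\la$ restricted to $S(m)$. Fix $L\ge1$
and put $\ell=Ld/\sqrt n$. Then $\ell\to\infty$ and $\ell=o(\sqrt n)$. For
$n-d<m\le n$ and $\kappa\in\Y_{m-1}$ we compare $P(y\mid\kappa)$ with
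\[
\tilde p_y(\kappa)=\frac{p_y^\up(\kappa)}{m\,|G_\kappa(y+i\ell)|^2}.
\]

\emph{Step 1: the mass of $\tilde p$.} Put $b_x=(m-1)p_x^\dn(\kappa)$. Since
$1/G_\kappa$ vanishes at an addable content $y$, formula \eqref{Ginv} gives
\[
\frac1{G_\kappa(y+i\ell)}=i\ell+\int_0^\infty\ell e^{-\ell s}e^{isy}
\sum_x\frac{b_xe^{-isx}}{y-x}\,ds.
\]
At a removable content $x$ we have $G_\kappa(x)=0$ and $G_\kappa'(x)=-1/b_x$. So
the functions $y\mapsto\sqrt{b_x}/(y-x)$ are orthonormal in $L^2(p^\up)$. By
Minkowski's inequality,
\begin{equation}\label{mass}
\sum_y\tilde p_y(\kappa)\le\frac{(\ell+\sqrt{m-1})^2}m=1+o(1).
\end{equation}

\emph{Step 2: an entropy identity.} Let $w_h=\log(1+\ell^2/h^2)$, and let
$\Theta(\kappa)$ be the sum of $w_h$ over the hook lengths $h$ of $\kappa$. When
the box $y$ is added, the hooks in its row and column grow by one. After
cancellations, the multiset of hook lengths gains $1$ and the distances from $y$
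to the other addable contents of $\kappa$. It loses the distances from $y$ to the
removable contents. By \eqref{G},
\[
\Theta(\kappa+y)-\Theta(\kappa)
=\log\frac{p_y^\up(\kappa)^2}{|G_\kappa(y+i\ell)|^2}+\log(1+\ell^{-2}).
\]
On the other hand, $p_y^\dn(\kappa+y)=1/(mp_y^\up(\kappa))$ gives
\[
\frac{P(y\mid\kappa)}{\tilde p_y(\kappa)}
=\frac{P_m(\kappa+y)}{P_{m-1}(\kappa)}\,
\frac{|G_\kappa(y+i\ell)|^2}{p_y^\up(\kappa)^2}.
\]
Take logarithms and expectations, with $\kappa=\la^{(m-1)}$. The sum over $m$
telescopes:
\begin{multline}\label{entropy}
\sum_{m=n-d+1}^n\E\sum_yP(y\mid\kappa)\log\frac{P(y\mid\kappa)}{\tilde p_y(\kappa)}\\
=\operatorname{Ent}(\la^{(n-d)})+\E\,\Theta(\la^{(n-d)})-\Theta(\la)
+d\log(1+\ell^{-2}).
\end{multline}
The Shannon entropy $\operatorname{Ent}$ is at most
$\log|\Y_n|=O(\sqrt n)=o(d)$, and the last term is also $o(d)$.

\emph{Step 3: $\Theta(\kappa)-\Theta(\la)\le o(d)$, uniformly over
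$\kappa\subset\la$ of size $n-d$.} Set $w_0=2w_1-w_2$. The function
$h\mapsto w_h$ is convex for $h>0$, with second derivative at most $4/h^2$.
Taking second differences,
\[
w_h=\sum_{q\ge1}c_q(q-|h|)_+,\qquad0\le c_q\le Cq^{-2},\qquad
\sum_{h\in\Z}w_h\le C\ell.
\]
Hooks of length $h$ correspond to a hole at some $x$ with a particle at $x+h$.
The number of pairs in the opposite order is larger by exactly $h$. So
\[
2\Theta(\kappa)-2\Theta(\la)=\sum_{x,x'}w_{x-x'}
\bigl[(1-\xi_\kappa(x))\xi_\kappa(x')-(1-\xi_\la(x))\xi_\la(x')\bigr].
\]
Let $\bar\rho(x)$ be the mean of $\rho$ over $[x/\sqrt n,(x+1)/\sqrt n]$. Write
$\xi_\la=\bar\rho+a$ and $\xi_\kappa=\bar\rho+b$. Then $b-a=\nabla f$, where
$f=\omega_\la-\omega_\kappa$ and $\nabla f(x)=f(x+1)-f(x)$. The last display
equals
\[
\langle a,w*a\rangle-\langle b,w*b\rangle+\langle1-2\bar\rho,w*\nabla f\rangle.
\]
We have $\langle b,w*b\rangle=\sum_qc_q\sum_x(b(x)+\dots+b(x+q-1))^2\ge0$. Next,
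$a=-\nabla e$ with $e(x)=\omega_\la(x)-\sqrt n\,\omega(x/\sqrt n)$, and
$|a|\le1$. Charging each pair $x,x+q$ to the point where $|e|$ is larger,
\[
\langle a,w*a\rangle\le2\sum_x\sum_qc_q\min(q,2|e(x)|)^2\le C\dist(\la,\omega)=o(d).
\]

It remains to bound the linear term. We have $f\ge0$, $\sum f=d$ and
$|\nabla f|\le1$. For a large constant $\Lambda$ put
$f_1=\min(f,\Lambda d/\sqrt n)$. The function $f-f_1$ is supported on at most
$\sqrt n/\Lambda$ sites, so it contributes at most
$C\ell\sqrt n/\Lambda=CLd/\Lambda$. For $f_1$, write $\rho=\rho_1+\rho_2$ with
$\rho_1$ bounded and Lipschitz and $\|\rho_2\|_{L^2}\le\eps$. By summation by
parts, $1-2\bar\rho_1$ contributes $O(\ell d/\sqrt n)=o(d)$. The symbol of the
operator $w*\nabla$ is bounded by $|\phi|\sum_qc_q\min(q^2,\pi^2\phi^{-2})\le C$.
Hence $\bar\rho_2$ contributes at most
\[
C\|\bar\rho_2\|_{\ell^2}\|f_1\|_{\ell^2}
\le C\eps n^{1/4}\bigl(\Lambda d^2/\sqrt n\bigr)^{1/2}=C\eps\sqrt\Lambda\,d.
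\]
Taking $\Lambda$ large and then $\eps$ small proves the claim.

\emph{Step 4: conclusion.} We have shown that \eqref{entropy} is at most $o(d)$
for each fixed $L$. The same is then true if $L\to\infty$ slowly enough, with
$\ell=o(\sqrt n)$, and we assume this from now on. Use \eqref{mass} and the
inequality $(\sqrt s-\sqrt t)^2\le s\log(s/t)-s+t$. They show that the average
over $m$ of $\E\sum_y(\sqrt{P(y\mid\kappa)}-\sqrt{\tilde p_y(\kappa)})^2$ tends
to zero. By \eqref{affinity} and monotonicity in $m$,
\begin{equation}\label{lower}
\cA_{n-d,0}\ge\frac1d\sum_{m=n-d+1}^n\E\sum_y
\frac{p_y^\up(\kappa)}{\sqrt m\,|G_\kappa(y+i\ell)|}-o(1).
\end{equation}

Take any sequence $\kappa\subset\la$ with $|\la\setminus\kappa|\le d$. The
function $\xi_\kappa(\lfloor x\rfloor)-\rho(x/\sqrt n)$ has a primitive of
$L^1$-norm $O(d)$. Integrating by parts in \eqref{G} we get, for fixed $z$ with
$\im z>0$,
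\[
\int\Bigl|\log\frac{\sqrt n\,G_\kappa(u\sqrt n+\ell z)}
{G(u+\ell z/\sqrt n)}\Bigr|\,du\le\frac{C_z\,d}{\ell\sqrt n}=\frac{C_z}L\to0.
\]
Apply this to a countable dense set of $z$ and pass to a subsequence. By Vitali's
theorem, for almost every $u$ the functions
$z\mapsto\sqrt n\,G_\kappa(u\sqrt n+\ell z)$ converge locally uniformly to the
constant $G(u+i0)$. They are the Cauchy transforms of the measures
$\frac{\sqrt n}\ell\sum_yp_y^\up(\kappa)\delta_{(y-u\sqrt n)/\ell}$. These
measures therefore converge vaguely to $|\im G(u+i0)|/\pi$ times Lebesgue
measure, and
\[
\frac{\sqrt n}\ell\sum_{0<y-u\sqrt n<\ell}
\frac{p_y^\up(\kappa)}{\sqrt m\,|G_\kappa(y+i\ell)|}
\to\frac{\sin\pi\rho(u)}\pi.
\]
The integral of the left side over $u$ is the sum over $y$ in \eqref{lower}. By
Fatou's lemma its lower limit is at least $\cE(\rho)$. The sequence $\kappa$ was
arbitrary, so the bound is uniform in $\kappa$ and $m$.
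\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1) for $d=o(n)$]
Let $\bar\mu\in\Y_d$ be $\mu$ without its first row, and let
\[
U=\Ind_{S(n-d)\times S(d)}^{S(n)}(1\otimes V_{\bar\mu}).
\]
By Pieri's rule, $U$ contains $V_\mu$, and its other components arise from $\mu$
by moving boxes to the first row. Such a move raises the sum of the contents by
at least $n-2d$. The mean of this sum is the normalized trace of the sum of all
transpositions, and it exceeds the value for $\mu$ by $d$. So $V_\mu$ has
relative dimension at least $1-d/(n-2d)$ in $U$, and we may replace $V_\mu$ by
$U$. Moreover,
$V_\la\otimes U=\Ind((\Res V_\la)\otimes(1\otimes V_{\bar\mu}))$. Hence all its
components satisfy
\begin{equation}\label{overlap}
|\nu\cap\la|\ge n-d.
\end{equation}

Choose $j$ with $\sqrt d\ll j\ll\sqrt n$. Let $(\la^{(n-d)},\zeta)$ be the random
pair of diagrams of $V_\la$ restricted to $S(n-d)\times S(d)$, and continue the
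chain $\la^{(m)}$ downward. By the Markov property, the mutual informations
satisfy
\[
\sum_{m\le n-d}I(\la^{(m)};\zeta\mid\la^{(m-1)})=I(\la^{(n-d)};\zeta)
\le\log|\Y_d|=O(\sqrt d).
\]
So for some $m$ with $n-d-j<m\le n-d$ the summand is $o(1)$. That summand bounds
$\E\sum_y(\sqrt{P(y\mid\kappa,\zeta)}-\sqrt{P(y\mid\kappa)})^2$. By
\eqref{affinity} and Proposition~\ref{relax},
\[
\cA_{m,d}\ge\cA_{m,0}-o(1)\ge\cE(\rho)-o(1).
\]

Let $\phi$ be the normalized character of $V_\la\otimes U$ restricted to
$S(n')$, where $n'=n-2j$, and extended by zero. It is the average of
$\chi^\la\phi_K$ over the $d$-element sets $K\subset\{1,\dots,n\}$, where
\[
\phi_K(\sigma)=\one_{\sigma\in S(n')}\,\one_{\sigma K=K}\,
\chi^{\bar\mu}(\sigma|_K).
\]
For a proportion $1-o(1)$ of the sets $K$, the point $1$ and at least $j$ of the
last $2j$ points lie outside $K$. For these sets the positive definite function
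$\phi_K$ is supported on a copy of $S(m)\times S(d)$ with $1$ in the first
factor. So \eqref{mono} gives
\[
\cA(\phi)\ge(1-o(1))\,\cA_{m,d}\ge\cE(\rho)-o(1).
\]

We apply Proposition~\ref{variational} to the random diagram of $\phi$.
Condition (a) follows from \eqref{xi} and \eqref{overlap}. For (b), use
\eqref{affinity}. The terms with $|y|>r\sqrt n$ contribute at most $1/r$ to
$\cA(\phi)$, by the Cauchy--Schwarz inequality and the variance of $p^\up$. Let
$\mathsf p_y,\mathsf p'_y$ be the laws of the configuration in the window around
$y$ under $P_{n'}$ and $P_{n'-1}$. Then
\[
\sum_\kappa\sqrt{P_{n'-1}(\kappa)P_{n'}(\kappa+y)}
\le\sum_\eta\sqrt{\mathsf p'_y(\eta)\,\mathsf p_y(\eta^y)}
\le e_y^M+\|\mathsf p_y-\mathsf p'_y\|_{\ell^1}^{1/2}.
\]
Removing one box affects at most $2M+1$ windows. So the last terms, summed over
$|y|\le r\sqrt n$, give $O(n^{1/4})$, and (b) follows. Finally, the restriction
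to $S(n')$ removed only $o(\sqrt n)$ boxes.
\end{proof}

\subsection{Limits with $d(\mu)=O(\sqrt n)$}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Again we may assume $\mu_1=n-d$ and $\rho_*=\rho$. The bound \eqref{overlap}
holds for any $d$, so $\sum_y|\omega_\nu(y)-\omega_\la(y)|\le2d$. Let $N_x$ be
the number of particles of $\nu$ in $\{x,\dots,x+L-1\}$, and let $N'_x$ be an
independent copy. By \eqref{xi},
\[
\frac1{\sqrt n}\sum_x\E|N_x-N'_x|\le\frac{8d}{\sqrt n}\le C,
\]
with $C$ independent of $L$. Let $D_L(\rho)$ be the value of $\E|N_x-N_x'|$ for
the sine process of density $\rho$. Correlation functions determine the law on
$L$ sites, so \eqref{sine} would imply $\int D_L(\rho(u))\,du\le C$. For
$0<\rho<1$, the number of particles of the sine process on $L$ sites is a sum of
independent Bernoulli variables whose variance is of order $\log L$. By the
central limit theorem $D_L(\rho)\to\infty$, and Fatou's lemma gives a
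contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bi3} P.~Biane, On the free convolution with a semi-circular
distribution, Indiana Univ. Math. J. 46 (1997).
\bibitem{Bi1} P.~Biane, Representations of symmetric groups and free
probability, Adv. Math. 138 (1998).
\bibitem{Bi2} P.~Biane, Approximate factorization and concentration for
characters of symmetric groups, Int. Math. Res. Not. (2001).
\bibitem{BBFM} J.~Borga, C.~Boutillier, V.~F\'eray, P.-L.~M\'eliot, A
determinantal point process approach to scaling and local limits of random Young
tableaux, Ann. Probab. 53 (2025).
\bibitem{BK} A.~Borodin, J.~Kuan, Asymptotics of Plancherel measures for the
infinite-dimensional unitary group, Adv. Math. 219 (2008); arXiv:0712.1848.
\bibitem{BOO} A.~Borodin, A.~Okounkov, G.~Olshanski, Asymptotics of Plancherel
measures for symmetric groups, J. Amer. Math. Soc. 13 (2000).
\bibitem{BO} A.~Borodin, G.~Olshanski, Asymptotics of Plancherel-type random
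partitions, J. Algebra 313 (2007).
\bibitem{BH} P.~Bourgade, J.~Huang, Loop equations characterize random matrix
statistics, arXiv:2607.07617.
\bibitem{PW} Bulk universality for polynomials of Wigner matrices, preprint,
arXiv:2612.10014.
\bibitem{CL} Z.~Che, B.~Landon, Local spectral statistics of the addition of
random matrices, arXiv:1701.00513.
\bibitem{GP} V.~Gorin, L.~Petrov, Universality of local statistics for
noncolliding random walks, arXiv:1608.03243.
\bibitem{GPV} M.~Guo, G.~Papanicolaou, S.~R.~S.~Varadhan, Nonlinear diffusion
limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118
(1988).
\bibitem{IR} J.~Irving, A.~Rattan, Minimal factorizations of permutations into
star transpositions, Discrete Math. 309 (2009).
\bibitem{J} K.~Johansson, Discrete orthogonal polynomial ensembles and the
Plancherel measure, Ann. of Math. 153 (2001).
\bibitem{K2} S.~Kerov, Anisotropic Young diagrams and Jack symmetric functions,
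Funct. Anal. Appl. 34 (2000).
\bibitem{K1} S.~Kerov, Asymptotic Representation Theory of the Symmetric Group
and its Applications in Analysis, Amer. Math. Soc., 2003.
\bibitem{L} E.~Lieb, Convex trace functions and the Wigner--Yanase--Dyson
conjecture, Adv. Math. 11 (1973).
\bibitem{LSM} E.~Lieb, T.~Schultz, D.~Mattis, Two soluble models of an
antiferromagnetic chain, Ann. Physics 16 (1961).
\bibitem{Mk} S.~Mkrtchyan, Entropy of Schur--Weyl measures, arXiv:1107.1541.
\bibitem{Ok} A.~Okounkov, Thoma's theorem and representations of the infinite
bisymmetric group, Funct. Anal. Appl. 28 (1994).
\bibitem{Sh} D.~Shlyakhtenko, $A$-valued semicircular systems, J. Funct. Anal.
166 (1999).
\bibitem{Shn} A.~Shnirelman, Ergodic properties of eigenfunctions, Uspekhi Mat.
Nauk 29 (1974).
\bibitem{Sn} P.~\'Sniady, Gaussian fluctuations of characters of symmetric
groups and of Young diagrams, Probab. Theory Related Fields 136 (2006).
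\bibitem{U} A.~Uhlmann, Relative entropy and the Wigner--Yanase--Dyson--Lieb
concavity in an interpolation theory, Comm. Math. Phys. 54 (1977).
\bibitem{VK} A.~Vershik, S.~Kerov, Asymptotic theory of characters of the
symmetric group, Funct. Anal. Appl. 15 (1981).
\end{thebibliography}
\end{document}
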